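# The Assouad dimension of the Weierstrass graph is $2+\log_b a$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph of $\sum_{n\ge0}a^n\cos(2\pi b^nx)$ has Assouad dimension $2+\log_b a$ for every integer $b\ge2$ and every $a\in(1/b,1)$. The formula extends to every real analytic generator for which the sum is not analytic, and to all rational bases. It also holds for Baire-generic real bases and for a large family of Takagi functions. It follows from a sharp bound on all Lipschitz slices of the graph.

## 1. Introduction

Throughout, $b>1$, $1/b<a<1$, and
$$\chi=\log(1/a),\qquad \alpha=\chi/\log b\in(0,1),\qquad \gamma=1/(ab).$$
For a Lipschitz function $\phi$ on $\mathbb T=\mathbb R/\mathbb Z$, the function
$$W^\phi(x)=\sum_{n\ge0}a^n\phi(b^nx)$$
is $\alpha$-Hölder. The choice $\phi=\cos 2\pi x$ gives the Weierstrass function, and $\phi=\operatorname{dist}(x,\mathbb Z)$ gives the Takagi function. We write $G(W)$ for the graph of $W$ over $[0,1]$.

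The Assouad dimension $\dim_A X$ is the infimum of those $s$ for which every set $X\cap B(x,R)$ can be covered by $O((R/r)^s)$ balls of radius $r$, uniformly in $x$ and $0<r<R$. Fraser [Fr, Question 17.11.1] asked for the Assouad dimension of the Weierstrass and Takagi graphs.

### Previous results

For integer $b$, the Weierstrass graph has Hausdorff dimension $2-\alpha$, by Shen [S], following [BBR]. Ren and Shen [RS] extended this to all analytic $\phi$ for which $W^\phi$ is not analytic. Real bases were recently treated by Iuzhakov for the cosine and by Liu in general; see [Li].

Much less was known about the Assouad dimension.

* Chrontsios-Garitsis [C] proved that for integer $b$ the Weierstrass and Takagi graphs have Assouad dimension less than $2$, and that their level sets have Assouad dimension less than $1$. His explicit bound for the cosine, valid when $ab\ge\pi+1$, is $2-\log(13/12)/(L\log b)$ with an integer $L=L(a,b)\ge2$.
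* Anttila, Bárány and Käenmäki [ABK] proved that the Takagi graph with $b=2$ has Assouad dimension less than $2$, equal to one plus the largest dimension of a slice. They gave a criterion for this to equal $2-\alpha$.
* Yu, Selmi, Liu and Liang [YSLL] gave bounds in terms of level sets and weak tangents, and recorded the exact value as open.
* H. Yu [Y] found Takagi graphs, with $ab<2$ and $b>3$, whose Assouad dimension exceeds $2-\alpha$.
* For a prevalent generator, all level sets have upper box dimension at most $1-\alpha$ [BKM].

### New results

Say that $W:\mathbb R\to\mathbb R$ has **thin slices** if for all $\varepsilon\in(0,1)$ and $\Lambda>0$ there is $C$ such that
$$\operatorname{Leb}\{x\in I:|W(x)-g(x)|\le r\}\le C|I|\left(\frac r{|I|^\alpha}\right)^{1-\varepsilon}\tag{1.1}$$
for all intervals $I$ with $|I|\le1$, all $\Lambda$-Lipschitz $g$, and all $r>0$. By Lemma 2.1 below, an $\alpha$-Hölder function with thin slices satisfies
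$$\dim_AG(W)=\dim_HG(W)=2-\alpha=2+\log_ba,\tag{1.2}$$
$$\dim_A\{x\in[0,1]:W(x)=g(x)\}\le1-\alpha\quad\text{for every Lipschitz }g.\tag{1.3}$$
By Marstrand's slicing theorem, the constant in (1.3) is best possible, even for affine $g$.

Call $b$ **expanding** if it is algebraic and all its conjugates have modulus greater than $1$. Every rational $b>1$ is expanding, so in particular every integer $b\ge2$ is.

**Theorem 1.** *Let $b$ be expanding, $a\in(1/b,1)$, and $\phi$ real analytic. Then either $W^\phi$ is real analytic, or it has thin slices and satisfies (1.2) and (1.3). The second alternative always holds for $\phi=\cos2\pi x$.*

**Theorem 2.** *The function $\sum_{n\ge0}a^n\phi(b^nx+z_n)$ has thin slices, and satisfies (1.2) and (1.3), for all $a\in(1/b,1)$ and all phases $(z_n)$, in each of the following cases:*

1. *$\phi=\cos2\pi x$ and $b$ is expanding;*
2. *$\phi$ is nonconstant and real analytic, and $b$ lies in a dense $G_\delta$ subset of $(1,\infty)$ that depends only on $\phi$.*

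Call $\gamma$ *exponentially separated* if there is $c>0$ such that, for infinitely many $n$, the $2^n$ sums $\sum_{k=1}^n\pm\gamma^k$ are $c^n$-separated. This is elementary for $\gamma\le1/2$ and for rational $\gamma$. By Hochman [H, proof of Theorem 1.8], it holds outside a set of Hausdorff dimension zero.

**Theorem 3.** *Let $b$ be an integer. The Takagi function has thin slices, and satisfies (1.2) and (1.3), if $b\ge3$ and $ab\ge\lceil b/2\rceil$, or if $b=2$ and $1/(2a)$ is exponentially separated. For $b=2$ this covers all rational $a$, and all $a$ outside a set of Hausdorff dimension zero.*

Section 8 shows that "analytic" cannot be replaced by "$C^\infty$" in Theorem 1. We do not prove (1.2) for every real $b$.

### Method

A slice that is too large generates an invariant measure with large entropy along slices (Section 4). This step follows the idea of Furstenberg's CP-chains [Fu]. The splitting of entropy into a slice part and a transverse part is as in Ledrappier [Le] and [RS].

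The main step is Proposition 5.1, which applies to arbitrary ergodic measures satisfying a mild nondegeneracy condition. We resample the low frequencies of the function. The measure is then locally close to a product in two different coordinate systems, which forces the transverse measure to be almost translation invariant. The use of product structure in several directions is inspired by the projection theorems of Orponen [O] and Wu [W], and by [H]. Resampling the past also appears, for Haar measure, in [Li].

Theorems 1 and 2 use only standard entropy and ergodic theory. Theorem 3 also uses a theorem of Jordan and Rapaport [JR].

## 2. Reduction to a uniform estimate

**Lemma 2.1.** *An $\alpha$-Hölder function with thin slices satisfies (1.2) and (1.3).*

*Proof.* Let $|I|=R\le1$ and $r\le R$. Split $I$ into equal subintervals of length in $[r/2,r]$. A subinterval that meets $\{|W-g|\le r\}$ is contained in $\{|W-g|\le Cr^\alpha\}$. By (1.1), there are $O((R/r)^{1-\alpha+\varepsilon})$ such subintervals. This proves (1.3).

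Applying this count to $O(R/r)$ constant functions $g$, we cover the part of the graph in any $R$-square by $O((R/r)^{2-\alpha+\varepsilon})$ squares of side $r$. Hence $\dim_AG(W)\le2-\alpha$.

By (1.1), the lift of Lebesgue measure to the graph gives mass $O(r^{1+(1-\alpha)(1-\varepsilon)})$ to each $r$-square. Hence $\dim_HG(W)\ge2-\alpha$. Finally, $\dim_H\le\dim_A$. ∎

For $z\in\mathbb T^{\mathbb Z}$ put
$$W_z(t)=\sum_{n\ge0}a^n\phi(z_n+b^nt),\qquad F_z(t)=\sum_{n\in\mathbb Z}a^n\big(\phi(z_n+b^nt)-\phi(z_n)\big).$$
Let $L_z$ be the part of $F_z$ with $n<0$, so that $F_z=W_z-W_z(0)+L_z$. These functions are jointly continuous in $(z,t)$. The function $L_z$ is $\kappa$-Lipschitz, where $\kappa=\operatorname{Lip}(\phi)/(ab-1)$.

Let $T$ be the shift, $(Tz)_n=z_{n+1}$. Let $Z\subset\mathbb T^{\mathbb Z}$ be closed and invariant under $T^{\pm1}$ and under the flow $z\mapsto(z_n+b^nt)_n$. Define
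$$Q_\Lambda(r)=\sup_{z\in Z,\ \operatorname{Lip}g\le\Lambda}\operatorname{Leb}\{t\in[0,1]:|W_z(t)-g(t)|\le r\}.$$
Our goal is the estimate
$$Q_\Lambda(r)=O(r^{1-\varepsilon})\quad\text{for all }\Lambda>0,\ \varepsilon\in(0,1).\tag{U}$$

Splitting off the first $n$ terms of $W_z$ gives
$$(W_z-g)(x+b^{-n}t)=a^n(W_{z^*}-g^*)(t),\qquad \operatorname{Lip}g^*\le\gamma^n\Lambda+(1-\gamma^n)\kappa,\tag{2.1}$$
with $z^*\in Z$. Given $I$, choose $n$ with $b^{-n-1}<|I|\le b^{-n}$. Then (2.1) shows that **(U) implies that $W_z$ has thin slices for every $z\in Z$.**

## 3. Coding and entropy

Fix $\tau,\tau'\in\mathbb R$. For $z\in Z$, let $x_n\in[\tau,\tau+1)$ be the lift of $z_n$. Put
$$d_n=bx_{n-1}-x_n,\qquad\omega_n=\lfloor d_n-\tau'\rfloor,\qquad\theta_n=z_n-b^nx_0\in\mathbb T,$$
$$t_n=\sum_{i=1}^nd_ib^{-i}=x_0-b^{-n}x_n\qquad(n\ge0).$$
The digits $\omega_n$ take finitely many values. Write $\omega_i^j=(\omega_i,\dots,\omega_j)$. Define the *past*, the *environment*, the *state* and the *height* by
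$$P=(d_n)_{n\le0},\qquad E=(\theta_n)_{n\ge0},\qquad S=(P,E),\qquad Y=F_\theta(x_0).$$
In the basic example, $b$ is an integer, $z_{n+1}=bz_n$ and $\tau=\tau'=0$. Then $E=0$, and $\omega_1,\omega_2,\dots$ are the base-$b$ digits of $x_0$.

The pair $(S,Y)$ takes values in a compact metric space. Since $\theta_{-k}=\sum_{i=1}^kb^{-i}d_{i-k}\bmod1$, the sequence $\theta$ is a continuous function of $S$, and $L_\theta$ depends only on $P$. We write
$$F_S=F_\theta,\quad L_P=L_\theta,\quad S_n=S\circ T^n,\quad Y_n=Y\circ T^n,\quad \mathcal F=\sigma(z_n:n\ge0).$$

**Lemma 3.1.**

(a) *The pair $(E,\omega_1^n)$ determines $d_1,\dots,d_n$, $t_n$ and $E\circ T^n$. Moreover, $\sigma(S_n)=\sigma(S,\omega_1^n)$ and $\mathcal F=\sigma(E,\omega_1,\omega_2,\dots)$.*

(b) *We have $Y=F_S(t_n)+a^nY_n$. Hence $\sigma(S_n,Y_n)=\sigma(S,Y,\omega_1^n)$.*

(c) *If $E$ is fixed and $x_0$ ranges over an interval of length $s$, then $\omega_1^n$ takes $O(n+sb^n)$ values.*

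*Proof.* (a) We have $\theta_0=0$, $d_1\equiv-\theta_1\pmod 1$, and $\theta_k\circ T=\theta_{k+1}+b^kd_1$. So $(E,\omega_1)$ and $(d_1,E\circ T)$ determine each other. Iterate this, and note that $x_0=\lim t_n$.

(b) Substitute $\theta_k\circ T^n=\theta_{k+n}+b^{k+n}t_n$ into $Y_n=\sum_ka^k\big(\phi(z_{k+n})-\phi(\theta_k\circ T^n)\big)$.

(c) For fixed $E$, the word is a right-continuous step function of $x_0$. It jumps only where $\theta_k+b^kx_0\equiv\tau\pmod1$ for some $1\le k\le n$. ∎

For a finite-valued random variable $U$, let $i(U|\mathcal B)$ be $-\log\Pr(U=u|\mathcal B)$ evaluated at $u=U$. Its mean is $H(U|\mathcal B)$. Conditional mutual information is denoted by $I(\cdot\,;\cdot\,|\,\cdot)$. Besides the chain rule and Pinsker's inequality, we use three standard facts.

**(E1)** If $\mathcal B\subset\mathcal C$, then $\|i(U|\mathcal B)-i(U|\mathcal C)\|_1\le H(U|\mathcal B)-H(U|\mathcal C)+2$.

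Indeed, $\xi=i(U|\mathcal C)-i(U|\mathcal B)$ satisfies $\mathbb Ee^\xi\le1$, so $\mathbb E\xi^+\le1$, and $|\xi|=2\xi^+-\xi$.

**(E2)** If $V$ takes values in a compact metric space, then $H(U|V)=\inf_q\mathbb E[-\log q(U|V)]$. The infimum is over strictly positive probability vectors $q(\cdot|v)$ that depend continuously on $v$.

This follows from Gibbs' inequality and the density of continuous functions in $L^1$.

**(E3)** If $\mathcal L$ is a $\mathcal B$-measurable list of at most $K$ values, then for every $s$,
$$\Pr(U\in\mathcal L\mid\mathcal B)\le\Pr(i(U|\mathcal B)\le s\mid\mathcal B)+Ke^{-s}.$$

For a $T$-invariant probability measure $m$ on $Z$, put
$$h=H_m(\omega_1|S),\qquad f=H_m(\omega_1|S,Y)\le h.$$
The number $f$ is the entropy along slices. By Lemma 3.1, $nh=H(\omega_1^n|S)\le n\log b+O(1)$. Therefore
$$h\le\log b.\tag{3.1}$$

## 4. Large slices produce invariant measures

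**Proposition 4.1.** *If (U) fails, then for some $\tau,\tau'$ there is an ergodic measure on $Z$ with $f>\log(ab)$.*

*Proof.* There are $\Lambda$ and $\varepsilon$ such that $Q_\Lambda(a^N)>a^{N(1-\varepsilon)}$ for infinitely many $N$. Hence there is $s>\log(ab)$ with the following property. For infinitely many $N$, there are $z\in Z$, a $\Lambda$-Lipschitz function $g$, and a $b^{-N}$-separated set $\Gamma\subset[0,1]$ such that
$$\#\Gamma\ge e^{sN},\qquad |W_z-g|\le a^N\ \text{ on }\Gamma.$$
Let $X$ be uniform on $\Gamma$, and let $\zeta=(z_n+b^nX)_n\in Z$. Along a subsequence, the measures
$$m_N=\frac1N\sum_{n<N}\operatorname{law}(T^n\zeta)$$
converge weakly to an invariant measure $m$. Choose $\tau$ with $m(z_0=\tau)=0$, and then $\tau'$ with $m(d_1-\tau'\in\mathbb Z)=0$. The map $(\omega_1,S,Y)$ is then continuous $m$-almost everywhere.

Evaluate the coding at $\zeta$. The variable $t_*=X-x_0$ takes at most two values, and it determines $\theta=(z_n+b^nt_*)_n$. Let $\mathcal W_n=\sigma(t_*,\omega_1^n)$. This $\sigma$-algebra determines $t_*+t_n=X-b^{-n}x_n$. So two points $X,X'$ in one atom of $\mathcal W_n$ satisfy $|X-X'|<b^{-n}$. In particular, $\mathcal W_N$ determines $X$.

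Two such points have the same $E\circ T^n$ and the same $d_1,\dots,d_n$. By Lemma 3.1(b), their values of $Y_n$ differ by
$$a^{-n}|F_z(X)-F_z(X')|\le2a^{N-n}+(\Lambda+\kappa)\gamma^n.$$
Thus the oscillation of $(S_n,Y_n)$ on the atoms of $\mathcal W_n$ tends uniformly to zero as $\min(n,N-n)\to\infty$. For any $q$ as in (E2), Gibbs' inequality and uniform continuity now give
$$sN\le\log2+\sum_{n<N}H(\omega_{n+1}|\mathcal W_n)\le N\int-\log q(\omega_1|S,Y)\,dm_N+o(N).$$
Let $N\to\infty$ and take the infimum over $q$. This gives $H_m(\omega_1|S,Y)\ge s$.

The process $(d_n)_{n\in\mathbb Z}$ determines $z$. So every invariant set agrees, modulo $m$, with a $P$-measurable set. Consequently $H_m(\omega_1|S,Y)$ is the average of the same quantity over the ergodic components of $m$. Some component therefore has $f>\log(ab)$. ∎

## 5. The entropy inequality

Given $m$, let $P$ and $\tilde P$ be copies of the past that are conditionally independent given $\mathcal F$. Call $m$ **nondegenerate** if there are an open interval $J$, Borel sets $A,\tilde A$ of pasts, an integer $r\ge1$, and $c>0$ such that:

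* $\Pr(x_0\in J,\ P\in A,\ \tilde P\in\tilde A)>0$;
* for all $p\in A$ and $\tilde p\in\tilde A$, the function $\psi=L_{\tilde p}-L_p$ is smooth on $J$ and satisfies $|\psi^{(r)}|\ge c$ and $|\psi''|\le1/c$ there.

**Proposition 5.1.** *If $m$ is ergodic and nondegenerate and $f>0$, then $h-f\ge\chi$. In particular, $f\le\log(ab)$ by (3.1).*

In the proof, constants $C$ and $O(\cdot)$ do not depend on the parameters $n,N,\ell$ unless indicated.

### Step 1. Entropy asymptotics

By Lemma 3.1, $i(\omega_1^n|S)$ and $i(\omega_1^n|S,Y)$ are Birkhoff sums, with means $nh$ and $nf$. By the ergodic theorem,
$$i(\omega_1^n|S)=nh+o(n),\qquad i(\omega_1^n|S,Y)=nf+o(n)\qquad\text{in }L^1.\tag{5.1}$$
Also $H(\omega_{j+1}|E,\omega_1^j)\le H(\omega_1|E,d_{1-j},\dots,d_0)$, and the right side tends to $h$. Hence
$$I(\omega_1^n;P|E)=H(\omega_1^n|E)-nh=o(n).\tag{5.2}$$

Write $[y]_n=\lfloor y/a^n\rfloor$. The triple $(S,\omega_1^j,[Y]_n)$ determines $S_j$, and it determines $Y_j$ to within $a^{n-j}$. By (E2), $H(\omega_{j+1}|S,\omega_1^j,[Y]_n)\le f+o(1)$ as $n-j\to\infty$. Summing over $j$ gives, uniformly in $0\le k<n$,
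$$H(\omega_{k+1}^n|S,\omega_1^k,[Y]_n)\le(n-k)f+o(n).\tag{5.3}$$

The chain rule gives
$$i([Y]_n|S)=i(\omega_1^n|S)+i([Y]_n|S,\omega_1^n)-i(\omega_1^n|S,[Y]_n).$$
The middle term has bounded mean, by Lemma 3.1(b). By (5.3) and (E1), the last term is within $o(n)$ of $i(\omega_1^n|S,Y)$ in $L^1$. So
$$i([Y]_n|S)=n(h-f)+o(n)\qquad\text{in }L^1.\tag{5.4}$$

### Step 2. Resampling the past

Let $N$ be large, and put $n_0=\lceil\alpha N\rceil$ and $M=\lceil2N/\alpha\rceil$. Then $b^{-n_0}\le a^N$ and $a^M\le b^{-2N}$.

Let $z$ and $\tilde z$ have law $m$ and be conditionally independent copies given $(E,\omega_1^M)$. Tildes denote functions of $\tilde z$. The two copies share $E$, $\omega_1^M$ and $t_1,\dots,t_M$. The function $\psi=L_{\tilde P}-L_P=F_{\tilde S}-F_S$ is $2\kappa$-Lipschitz, and Lemma 3.1(b) gives
$$\tilde Y=Y+\psi(t_M)+O(a^M).\tag{5.5}$$

Let $G$ be the event
$$P\in A,\qquad\tilde P\in\tilde A,\qquad\operatorname{dist}(x_0,\mathbb R\setminus J)\ge1/N,\qquad|\psi'(x_0)|\ge b^{-\alpha N/2}.$$
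On $G$, let $\lambda$ be the integer power of $2$ with $\lambda\le|\psi'(x_0)|<2\lambda$. Off $G$, put $\lambda=0$. Then $\lambda$ takes $O(N)$ values. Put
$$\mathcal S=\sigma(E,P,\tilde P,\lambda),$$
and note that $G\in\mathcal S$.

Let $U$ be a finite-valued function of $z$, and let $\sigma(S)\subset\mathcal B\subset\sigma(z)$. The chain rule, conditional independence and (5.2) give
$$H(U|\mathcal B)-H(U|\mathcal B\vee\mathcal S)\le I(z;\tilde P|E)+H(\lambda)=I(\omega_1^M;\tilde P|E)+O(\log N)=o(N),\tag{5.6}$$
uniformly in $U$ and $\mathcal B$. The same holds with the two copies interchanged.

We claim that
$$\liminf_{N\to\infty}\Pr(G)>0.\tag{5.7}$$
By martingale convergence, $\Pr(x_0\in J,\ P\in A,\ \tilde P\in\tilde A)$ tends to the positive probability in the definition of nondegeneracy. The distance condition removes probability $o(1)$. If $r=1$, the derivative condition is automatic for large $N$.

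Suppose that $r\ge2$, and let $k=\lfloor\alpha N/(2r)\rfloor$. For $P\in A$ and $\tilde P\in\tilde A$, every divided difference of $\psi'$ at $r$ points of $J$ has modulus at least $c/(r-1)!$. So, for large $N$, the set $\{t\in J:|\psi'(t)|<b^{-\alpha N/2}\}$ cannot contain $r$ points that are $b^{-k}$-separated. By Lemma 3.1(c), if $x_0$ lies in this set, then $\omega_1^k$ lies in an $\mathcal S$-measurable list of $O(k)$ words. On the other hand, $i(\omega_1^k|\mathcal S)=kh+o(N)$ in $L^1$, by (5.1), (5.6) and (E1). Since $h>0$, (E3) shows that this event has probability $o(1)$. This proves (5.7).

### Step 3. Digits are almost independent of both heights

For $n_0\le n\le N$, let $\mathcal G_n=\mathcal S\vee\sigma([Y]_N,\omega_1^n)$. Put $B=\omega_{n_0+1}^N$. By (5.3),
$$H(B|\mathcal G_{n_0})\le(N-n_0)f+o(N).$$
Since $H(B|S,Y,\omega_1^{n_0})=(N-n_0)f$, inequality (5.6) gives
$$H(B|\mathcal G_{n_0},Y)\ge(N-n_0)f-o(N).$$
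By (5.5), $Y=\tilde Y-\psi(t_{n_0})+O(a^N)$. So $[Y]_N$ has $O(1)$ possible values given $(\mathcal S,\omega_1^{n_0},\tilde Y)$. Applying (5.6) to $\tilde z$ therefore gives
$$H(B|\mathcal G_{n_0},\tilde Y)\ge(N-n_0)f-o(N).$$

Fix an integer $\ell\ge1$. For $n_0\le n\le N-2\ell$, put $B_n=\omega_{n+1}^{n+2\ell}$ and
$$\delta_n=I(B_n;Y|\mathcal G_n)+I(B_n;\tilde Y|\mathcal G_n)+I(B_n;\mathcal S|S_n,Y_n).$$
Note that $\mathcal G_n\vee\sigma(Y)=\mathcal S\vee\sigma(S_n,Y_n)$. By the chain rule, each of the three terms is a sum of $2\ell$ nonnegative one-digit terms. By the three entropy bounds above, the one-digit terms for $n_0\le n<N$ sum to $o(N)$. Hence, for fixed $\ell$,
$$\sum_n\delta_n=o(N).\tag{5.8}$$

Let $U_n=\omega_{n+1}^{n+\ell}$. Apply (E1) twice, with $\mathcal C=\mathcal G_n\vee\sigma(Y)$, to get
$$\|i(U_n|\mathcal G_n)-i(U_n|S_n,Y_n)\|_1\le\delta_n+4.$$
Now (5.1), the assumption $f>0$ and Markov's inequality give
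$$\Pr\big(i(U_n|\mathcal G_n)\le\ell f/2\big)\le\epsilon_\ell+C\delta_n.\tag{5.9}$$
Here and below, $\epsilon_\ell$ denotes a quantity independent of $n$ and $N$ that tends to zero as $\ell\to\infty$.

### Step 4. Almost invariance under translation

For a probability measure $\nu$ on $\mathbb R$, let $\nu^\rho$ be the density of $\nu*\operatorname{Unif}[0,\rho]$. If two random variables differ by at most $s$, then their smoothed densities differ by at most $2s/\rho$ in $L^1$. Put
$$R(\nu,\rho)=\|\nu^\rho(\cdot+\rho)-\nu^\rho\|_1\le2.$$
This is a convex function of $\nu$.

Fix $n\in[n_0,N-2\ell]$. Condition on $\mathcal G_n$, and work on $G$. We use the following notation.

* $\nu$ and $\tilde\nu$ are the conditional laws of $Y$ and $\tilde Y$.
* $p_w$ is the conditional probability that $B_n=w$.
* For $p_w>0$, $\nu_w$ and $\tilde\nu_w$ are the laws of $Y$ and $\tilde Y$ given also that $B_n=w$, and $t(w)$ is the corresponding value of $t_{n+2\ell}$.
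* $D(w)=\|\nu_w-\nu\|+\|\tilde\nu_w-\tilde\nu\|$, in total variation norm.

Pinsker's inequality gives
$$\mathbb E\Big[1_G\sum_wp_wD(w)\Big]\le C\sqrt{\delta_n}.\tag{5.10}$$

The points $t(w)$ and $t_M$ lie within $O(b^{-n})=O(b^{-\alpha N})$ of $x_0$. For large $N$, this neighbourhood is contained in $J$. Since $|\psi''|\le1/c$, we have $\lambda/2\le|\psi'|\le3\lambda$ on it. Also $a^M\le\lambda b^{-N}$. So, given $B_n=w$, (5.5) reads
$$\tilde Y=Y+\psi(t(w))+O(\lambda b^{-n-2\ell}).$$
Let $\rho$ lie in the window
$$\lambda b^{\ell-n}\le\rho\le\lambda b^{\ell-n+1}.\tag{5.11}$$
Comparing $\nu$ with $\nu_w$, then $\nu_w$ with $\tilde\nu_w$, and then $\tilde\nu_w$ with $\tilde\nu$, we get
$$\|\tilde\nu^\rho(\cdot+\psi(t(w)))-\nu^\rho\|_1\le D(w)+Cb^{-3\ell}.\tag{5.12}$$

Call two words $w,w'$ *far* if $|t(w)-t(w')|\ge b^{-n-\ell}$. For such a pair, the number $s=|\psi(t(w))-\psi(t(w'))|$ satisfies
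$$C^{-1}b^{-2\ell}\le s/\rho\le Cb^{-\ell}.$$
Applying (5.12) to both words gives
$$\|\nu^\rho(\cdot+s)-\nu^\rho\|_1\le D(w)+D(w')+Cb^{-3\ell}.$$
Write $\rho=js+s'$ with an integer $0\le j\le Cb^{2\ell}$ and $0\le s'<s$. The triangle inequality gives
$$R(\nu,\rho)\le Cb^{2\ell}\big(D(w)+D(w')\big)+Cb^{-\ell}.\tag{5.13}$$

Now choose $w$ and $w'$ independently with law $(p_w)$. Fix $w'$. If $w$ is not far from $w'$, then $x_n=b^n(x_0-t_n)$ is confined to an interval of length $O(b^{-\ell})$. By Lemma 3.1(c), applied to $T^nz$, the first $\ell$ digits of $w$ then lie in a list of $O(\ell)$ words. By (E3), the probability that $w$ and $w'$ are not far is at most
$$\pi_n=\Pr\big(i(U_n|\mathcal G_n)\le\ell f/2\ \big|\ \mathcal G_n\big)+C\ell e^{-\ell f/2}.$$
Averaging (5.13) over far pairs, and using $R\le2$ for the other pairs, we obtain
$$R(\nu,\rho)\le Cb^{2\ell}\sum_wp_wD(w)+Cb^{-\ell}+2\pi_n.\tag{5.14}$$

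Let $\mu$ be the conditional law of $Y$ given $\mathcal S$, so that $\mu=\mathbb E[\nu|\mathcal S]$. On $G$, let $R_n$ be the supremum of $R(\mu,\rho)$ over the window (5.11). Off $G$, put $R_n=0$. The window is $\mathcal S$-measurable, and the right side of (5.14) does not depend on $\rho$. So convexity, (5.9) and (5.10) give
$$\mathbb ER_n\le Cb^{2\ell}\sqrt{\delta_n}+C\delta_n+\epsilon_\ell.$$
By (5.8) and the Cauchy–Schwarz inequality,
$$\limsup_{N\to\infty}\frac1N\sum_{n=n_0}^{N-2\ell}\mathbb ER_n\le\epsilon_\ell.\tag{5.15}$$

### Step 5. Conclusion

Let $\mathsf H(\rho)=-\int\mu^\rho\log\mu^\rho$. As in [V], $\mathsf H(\rho)-\log\rho$ is the entropy of $\mu$ with respect to a grid of mesh $\rho$, averaged over all translates of the grid. If $a^{k+1}<\rho\le a^k$, it therefore differs by $O(1)$ from
$$H_k:=\mathbb E\big[i([Y]_k|\mathcal S)\,\big|\,\mathcal S\big].$$
By (5.4), (5.6) and (E1), we have $\|H_k-k(h-f)\|_1=o(N)$ uniformly for $0\le k\le M$. Also $H_k\le H_{k'}+\log2$ whenever $k\le k'$. Apply the first estimate at $k=M$ and at the multiples of $\lceil\eta N\rceil$, interpolate with the second, and let $\eta\to0$. This gives
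$$\mathbb E\sup_{a^M\le\rho\le1}\Big|\mathsf H(\rho)-\Big(1-\frac{h-f}\chi\Big)\log\rho\Big|=o(N).\tag{5.16}$$

Next, $\mu^{2\rho}=\frac12\big(\mu^\rho+\mu^\rho(\cdot-\rho)\big)$. The inequality $\log x\le x-1$ implies, for $u,v\ge0$,
$$u\log u+v\log v-(u+v)\log\frac{u+v}2\le|u-v|.$$
Integrating this yields
$$\mathsf H(2\rho)-\mathsf H(\rho)\le R(\mu,\rho).\tag{5.17}$$

On $G$, put $\rho_1=\lambda b^{3\ell-N}$. Let $\rho_2$ be the largest number of the form $2^j\rho_1$ that does not exceed $\lambda b^{\ell-n_0}$. For large $N$, both numbers lie in $[a^M,1]$, and
$$\log(\rho_2/\rho_1)=(1-\alpha)N\log b+O_\ell(1).$$
Each of the scales $\rho_1,2\rho_1,\dots,\rho_2$ lies in a window (5.11), and each window contains $O(1)$ of them. So (5.17) gives $\mathsf H(\rho_2)-\mathsf H(\rho_1)\le C\sum_nR_n$ on $G$. Take expectations and use (5.15) and (5.16):
$$\Pr(G)\Big(1-\frac{h-f}\chi\Big)(1-\alpha)\log b\le C\epsilon_\ell+o(1).$$
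The event $G$ does not depend on $\ell$. Let $N\to\infty$ and then $\ell\to\infty$. By (5.7), we conclude that $h-f\ge\chi$. ∎

Combining Propositions 4.1 and 5.1 gives the following criterion.

**Corollary 5.2.** *Suppose that, for all $\tau,\tau'$, every ergodic measure on $Z$ with $h>\log(ab)$ is nondegenerate. Then (U) holds.*

## 6. Analytic generators

Call a nonconstant real analytic $\phi$ **reduced** if the set $\{j\ge1:\hat\phi(j)\ne0\}$ has greatest common divisor $1$, and no two of its elements have ratio $b^n$ with $n\ge1$. The cosine is reduced.

**Proposition 6.1.** *If $b$ is expanding and $\phi$ is reduced, then (U) holds for $Z=\mathbb T^{\mathbb Z}$.*

*Proof.* We show that every ergodic $m$ with $h>0$ is nondegenerate.

*The coordinate $z_{-1}$ is not $\mathcal F$-measurable.* Let $\Pi(X)=\sum_{i=0}^kp_iX^i\in\mathbb Z[X]$ be the minimal polynomial of $b$. Write $\Pi(X)=(b-X)\sum_{i<k}q_iX^i$, so that $q_{k-1}\neq0$. Put
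$$v_n=\sum_{i=0}^kp_ix_{n+i}=\sum_{i<k}q_id_{n+i+1},\qquad c_n=\lfloor v_n\rfloor,\qquad\mathcal U=\sigma(v_n\bmod1:n\in\mathbb Z).$$
The process $(c_n)$ is finite-valued, and $\mathcal U$ is shift invariant. Since $\Pi(b)=0$, we have $v_n\equiv\sum_ip_i\theta_{n+i}\pmod1$. Thus $\mathcal U\subset\sigma(S)$.

The variables $c_n$ with $n\le-k$ are functions of $P$, and $(S,c_{1-k})$ determines $d_1$. Hence
$$H\big(c_{1-k}\,\big|\,\mathcal U,(c_n)_{n\le-k}\big)\ge H(c_{1-k}|S)\ge h.$$
The left side equals $\lim\frac1nH(c_1,\dots,c_n|\mathcal U)$. Applying the chain rule in the reverse order shows that this limit also equals $H(c_{-1}|\mathcal U,(c_n)_{n\ge0})$. So $v_{-1}$ is not a function of $(v_n)_{n\ge0}$.

All roots of $\Pi$ lie outside the closed unit disc, so $1/\Pi$ has absolutely summable Taylor coefficients. Consequently $(v_n)_{n\ge0}$ determines the bounded sequence $(x_n)_{n\ge0}$, and hence generates $\mathcal F$. Thus $v_{-1}$ is not $\mathcal F$-measurable, and neither is $z_{-1}$.

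*Nondegeneracy.* Let $P,\tilde P$ be conditionally independent given $\mathcal F$. By the first part, $\theta_{-1}\ne\tilde\theta_{-1}$ with positive probability. Choose a point $(x,p,\tilde p)$ with this property in the support of the law of $(x_0,P,\tilde P)$. For $\psi=L_{\tilde p}-L_p$ we have
$$\psi'(t)=\sum_{n\ge1}\sum_{j\ne0}2\pi ij\,\gamma^n\hat\phi(j)\big(e^{2\pi ij\tilde\theta_{-n}}-e^{2\pi ij\theta_{-n}}\big)e^{2\pi ijb^{-n}t}.$$
This series converges absolutely. Because $\phi$ is reduced, the frequencies $jb^{-n}$ with $\hat\phi(j)\neq0$ are distinct, and some coefficient with $n=1$ is nonzero. Hence $\psi$ is a nonconstant real analytic function. So $\psi^{(r)}(x)\ne0$ for some $r\ge1$.

Every derivative of $L_p(t)$ is jointly continuous in $(p,t)$. Small neighbourhoods $J,A,\tilde A$ of $x,p,\tilde p$ therefore witness nondegeneracy. Corollary 5.2 finishes the proof. ∎

This proves Theorem 2(1) and the last assertion of Theorem 1.

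**Proof of Theorem 1.** We use the normalization of [Li, Proposition 2.3], and include its proof. For $j\ge1$, let $j^*=\min(jb^{\mathbb Z}\cap\mathbb N)$ and write $j=j^*b^{n_j}$. Then $n_j\ge0$ and $a^{-n_j}\le j$. Moreover,
$$\sum_{n\ge0}a^ne^{2\pi ijb^nx}=a^{-n_j}\sum_{n\ge0}a^ne^{2\pi ij^*b^nx}-a^{-n_j}\sum_{0\le n<n_j}a^ne^{2\pi ij^*b^nx}.$$
The last term has frequencies at most $j$, and its coefficients have total size $O(j)$. Multiply by $\hat\phi(j)$, which decays exponentially, and sum over $j$. We obtain
$$W^\phi=W^{\phi_1}+\Phi,\qquad\phi_1(x)=2\operatorname{Re}\sum_{j\ge1}\hat\phi(j)a^{-n_j}e^{2\pi ij^*x}.$$
Here $\phi_1$ and $\Phi$ extend to bounded holomorphic functions on a strip around $\mathbb R$. In particular, $\Phi$ is Lipschitz.

If $\phi_1=0$, then $W^\phi$ is real analytic. Otherwise $\phi_1(x)=\phi_0(k_0x)$ for some $k_0\in\mathbb N$ and some reduced $\phi_0$. Then $W^\phi(x)=W^{\phi_0}(k_0x)+\Phi(x)$. By Proposition 6.1, $W^{\phi_0}$ has thin slices. This property is preserved by the substitution $x\mapsto k_0x$ and by adding a Lipschitz function. ∎

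**Proof of Theorem 2(2).** After rescaling $x$, we may assume that the frequencies of $\phi$ have greatest common divisor $1$. Take $Z=\mathbb T^{\mathbb Z}$.

Consider the numbers $b=u+v\sqrt2$ with $u,v\in\mathbb Q$, $v>0$ and $u-v\sqrt2>1$. They are dense in $(1,\infty)$. They are expanding, and none of their positive powers is rational. So $\phi$ is reduced for these $b$, and (U) holds for them and for all $a\in(1/b,1)$.

For an integer $k\ge2$, let $\mathcal O_k$ be the interior of the set of parameters $(a,b)$ for which $Q_k(r)=O(r^{1-1/k})$. We claim that $\mathcal O_k$ contains every $(a_0,b_0)$ at which (U) holds.

Fix a compact neighbourhood of $(a_0,b_0)$. Choose $\Lambda\ge k$ with $\Lambda\ge\kappa$ on this neighbourhood, and write $Q=Q_\Lambda$. Translating $g$ shows that $Q(jr)\le jQ(r)$ for $j\in\mathbb N$.

Cover $[0,1]$ by consecutive intervals of length $b^{-n}$ inside $[0,2]$. Those that meet $\{|W_z-g|\le a^{n+j}\}$ are contained in $\{|W_z-g|\le Ca^n\}$. Their total length is therefore at most $C_0Q(a^n)$, with $C_0$ uniform on the neighbourhood. Applying (2.1) on each of them gives
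$$Q(a^{n+j})\le C_0Q(a^n)Q(a^j).\tag{6.1}$$

Choose $n$ with $3C_0Q^{a_0,b_0}(a_0^n)<a_0^{n(1-1/k)}$, where superscripts indicate the parameters. The function $W_z|_{[0,1]}$ depends continuously on $(a,b)$ in the supremum norm, uniformly in $z$. So for $(a,b)$ close to $(a_0,b_0)$,
$$C_0Q^{a,b}(a^n)\le C_0Q^{a_0,b_0}(3a_0^n)\le a^{n(1-1/k)}.$$
Iterating (6.1) proves the claim.

It follows that the set
$$\{b>1:(a,b)\in\mathcal O_k\text{ for all }a\text{ with }1/b+1/k\le a\le1-1/k\}$$
is dense. It is open by compactness. For $b$ in the intersection of these sets over all $k$, (U) holds for every $a\in(1/b,1)$. ∎

## 7. Takagi functions

We use the following case of [JR, Theorem 1.1].

> Let $\gamma\in(0,1)$ be exponentially separated. Let $(\eta_k)_{k\ge1}$ be a stationary ergodic $\pm1$-valued process of entropy $h_0$. Then the law of $\sum_k\eta_k\gamma^k$ has dimension $\min\{1,h_0/\log(1/\gamma)\}$.

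**Proof of Theorem 3.** In both cases of the theorem, $ab\ge\lceil b/2\rceil$ and $\gamma$ is exponentially separated. Take $Z=\{z:z_{n+1}=bz_n\text{ for all }n\}$. Let $m$ be ergodic with $h>\log(ab)$. By Corollary 5.2, it suffices to show that $m$ is nondegenerate.

On $Z$ we have $E=0$ and $d_n\in\mathbb Z$. So $(\omega_n)$ is a generating process, and $h$ is the entropy of $m$. Since $m$ is ergodic and $h>0$, the law of $z_0$ has no atoms.

Put $s_n=1$ if $z_n\in[0,1/2)$, and $s_n=-1$ otherwise. Since $\theta_{-k}\in b^{-k}\mathbb Z/\mathbb Z$, the function $L_P$ is affine on each component of $\mathbb R\setminus\frac12\mathbb Z$. Its slope at $x_0$ is almost surely
$$\Delta=\sum_{k\ge1}\gamma^ks_{-k}.$$

The finite-valued process $\xi_n=(\omega_{n+1},s_n)$ is generating, and $\sigma(\xi_n:n\ge0)=\mathcal F$. Thus $H(\xi_{-n}^{-1}|\mathcal F)=nh$ and $H(\xi_{-n}^{-1})=nh+o(n)$. In particular,
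$$I(s_{-n}^{-1};\mathcal F)=o(n).\tag{7.1}$$

Given $z_0$ and $s_{-1}$, there are at most $\lceil b/2\rceil$ possible values of $z_{-1}$. So the entropy $h_0$ of the process $(s_n)$ satisfies
$$h_0\ge H(s_{-1}|\mathcal F)\ge h-\log\lceil b/2\rceil>0.$$
By [JR], the law of $\Delta$ has positive dimension. Hence $\liminf\frac1nH(\lfloor\Delta/\gamma^n\rfloor)>0$.

Given $s_{-n}^{-1}$, the variable $\lfloor\Delta/\gamma^n\rfloor$ has $O(1)$ possible values. If $\Delta$ were $\mathcal F$-measurable, (7.1) would give $H(\lfloor\Delta/\gamma^n\rfloor)=o(n)$, a contradiction.

So two pasts that are conditionally independent given $\mathcal F$ satisfy $\Delta<\tilde\Delta$ with positive probability. There are then a component $J$ of $\mathbb R\setminus\frac12\mathbb Z$ and rationals $c_1<c_2$ such that
$$\Pr(x_0\in J,\ \Delta\le c_1,\ \tilde\Delta\ge c_2)>0.$$
Let $A$ consist of the pasts $p$ for which $L_p$ is affine on $J$ with slope at most $c_1$. Define $\tilde A$ in the same way with slope at least $c_2$. These sets witness nondegeneracy with $r=1$. ∎

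## 8. Smoothness is not enough

**Proposition 8.1.** *For every integer $b\ge2$ and every $a\in(1/b,1)$, there are $C^\infty$ generators $\phi$ with $\dim_AG(W^\phi)$ arbitrarily close to $2$.*

*Proof.* Fix $k\ge2$. Take a smooth $\phi\ge0$ with maximum $1$, supported in $(0,b^{-2k})$ modulo $1$. Let $K$ be the set of points of $[0,1]$ that have a base-$b^k$ expansion without the digit $0$. For $x\in K$, the orbit $b^nx\bmod1$ avoids $(0,b^{-2k})$. So $W^\phi=0$ on $K$. On the other hand, every closed interval of length $b^{-n}$ contains a point where $W^\phi\ge a^n$.

Put $r=b^{-kn}$, $j=\lceil\alpha n\rceil$ and $R=b^{-kj}\le a^{kn}$. A construction interval of $K$ of length $R$ contains $(b^k-1)^{n-j}$ construction intervals of length $r$. On each of these, $W^\phi$ takes every value in $[0,R]$. So covering the part of the graph in one $R$-square requires at least a constant times $(b^k-1)^{n-j}R/r$ balls of radius $r$. Letting $n\to\infty$ gives
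$$\dim_AG(W^\phi)\ge1+\frac{\log(b^k-1)}{\log b^k},$$
and the right side tends to $2$ as $k\to\infty$. ∎

## References

[ABK] R. Anttila, B. Bárány, A. Käenmäki, *Slices of the Takagi function*, arXiv:2305.08181.

[BBR] K. Barański, B. Bárány, J. Romanowska, *On the dimension of the graph of the classical Weierstrass function*, Adv. Math. 265 (2014).

[BKM] Z. Buczolich, A. Käenmäki, B. Maga, *Level sets of prevalent Weierstrass functions*, preprint.

[C] E.-K. Chrontsios-Garitsis, *On the Assouad dimension of Weierstrass function graphs*, arXiv:2608.11145.

[Fr] J. M. Fraser, *Assouad Dimension and Fractal Geometry*, Cambridge Tracts in Mathematics 222, 2020.

[Fu] H. Furstenberg, *Ergodic fractal measures and dimension conservation*, Ergodic Theory Dynam. Systems 28 (2008).

[H] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

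[JR] T. Jordan, A. Rapaport, *Dimension of ergodic measures projected onto self-similar sets with overlaps*, arXiv:1908.00271.

[Le] F. Ledrappier, *On the dimension of some graphs*, Contemp. Math. 135 (1992).

[Li] P. Liu, *Hausdorff dimension of graphs of Weierstrass-type functions*, arXiv:2612.15169.

[O] T. Orponen, *On the Assouad dimension of projections*, arXiv:1902.04993.

[RS] H. Ren, W. Shen, *A dichotomy for the Weierstrass-type functions*, Invent. Math. 226 (2021).

[S] W. Shen, *Hausdorff dimension of the graphs of the classical Weierstrass functions*, Math. Z. 289 (2018).

[V] P. P. Varjú, *Absolute continuity of Bernoulli convolutions for algebraic parameters*, J. Amer. Math. Soc. 32 (2019).

[W] M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, arXiv:2503.21923.

[Y] H. Yu, *Weak tangents and level sets of Takagi functions*, arXiv:1611.04172.

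[YSLL] B. Yu, B. Selmi, J. Liu, Y. Liang, *The Assouad dimension of graphs: an affirmative answer to Fraser's question*, arXiv:2610.37477.
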